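# Hausdorff dimension and prescribed angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Borel set in $\mathbb R^n$ of Hausdorff dimension greater than $n/2$ contains a right angle. This is sharp, and was open for every odd $n\ge3$. We also prove that dimension greater than $(n+1)/2$ forces every angle in $(0,\pi)$; the previous threshold was $n-1$. When $n\equiv6\pmod 8$, the sharp threshold $n/2$ forces every such angle. These results answer three questions of Máthé.

## 1. Introduction

For $E\subset\mathbb R^n$, $n\ge2$, let $\mathcal A(E)\subset[0,\pi]$ be the set of angles formed by triples of distinct points of $E$. Keleti asked for the value of
$$C(n,\alpha)=\sup\{\dim_H E:\ E\subset\mathbb R^n\text{ compact},\ \alpha\notin\mathcal A(E)\}.$$

### Previous results

To my knowledge, the best general bounds are the following. The upper bounds and the first row are due to Harangi, Keleti, Kiss, Maga, Máthé, Mattila and Strenner [6]. The other lower bounds are due to Máthé [10].

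| $\alpha$ | lower bound | upper bound |
|---|---|---|
| $0,\ \pi$ | $n-1$ | $n-1$ |
| $\pi/2$ | $n/2$ | $\lceil n/2\rceil$ |
| other angles | $n/8$ ($n/4$ if $\cos^2\alpha\in\mathbb Q$) | $n-1$ |

Iosevich, Mourgoglou and Palsson [7] showed that $\mathcal A(E)$ has positive measure if $\dim_HE>(n+1)/2$. The preprint [8] gives that conclusion for $\dim_HE>n/2$. Neither result produces a prescribed angle.

Máthé [10, §9] asked the following questions about Borel sets.

1. For each $\alpha\in(0,\pi)$, is there $c_\alpha<1$ such that $\dim_HE>c_\alpha n$ implies $\alpha\in\mathcal A(E)$, for all $n\ge2$?
2. Is there a constant $C$ such that dimension $n/2+C$ forces every angle in $(0,\pi)$?
3. Does dimension greater than $n/2$ force a right angle?

### New results

Let $E\subset\mathbb R^n$ be a Borel set, $n\ge2$.

**Theorem 1.** If $\dim_HE>n/2$, then $\pi/2\in\mathcal A(E)$. Hence $C(n,\pi/2)=n/2$ for all $n\ge2$.

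**Theorem 2.** We have $(0,\pi)\subset\mathcal A(E)$ if either

* (a) $\dim_HE>(n+1)/2$, or
* (b) $n\equiv6\pmod8$ and $\dim_HE>n/2$.

**Theorem 3.** If $\dim_HE>n/2$, then $\mathcal A(E)$ contains a dense open subset of $(0,\pi)$. If $n$ is even, it also contains Lebesgue almost every angle.

All three questions therefore have affirmative answers, with $c_\alpha=2/3$ and any $C>1/2$. By Máthé's right-angle-free set, the threshold for containing all of $(0,\pi)$ is sharp in Theorem 2(b), and within $1/2$ of sharp in Theorem 2(a). We do not determine $C(n,\alpha)$ for individual angles $\alpha\ne\pi/2$.

### Method

We start from the idea of Pham [14]: write a nonlinear function as $\langle P,Q\rangle$ and read it as the orthogonal projection of $P$ in the direction $Q/|Q|$. Projections are then well behaved once the dimensions of the points and of the directions sum to more than $n$. (See also [2] for dot products.)

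A right angle at $z$ means that $y$ and $z$ have the same projection in the direction of $x-z$. Here the direction depends on one of the projected points. Section 3 shows that the same dimensional condition still suffices.

For other angles, the main new ingredient is a positivity inequality for directions (Proposition 4.1). In both arguments we take $y$ much closer to $z$ than $x$ is, as was done in [6] for approximate angles. We also discard pairs that lie in heavy tubes, as in [5].

The only deep input is Ren's radial projection theorem [15], stated below.

## 2. Preliminaries

Write $S=S^{n-1}$, let $m$ be its normalized surface measure, and put $\pi_z(x)=(x-z)/|x-z|$. For a measure $\lambda$, write $|\lambda|$ for its mass, $\pi_z\lambda$ for its image under $\pi_z$, and
$$I_t(\lambda)=\iint|x-z|^{-t}\,d\lambda(x)\,d\lambda(z),\qquad \widehat\lambda(\xi)=\int e^{-2\pi i x\cdot\xi}\,d\lambda(x).$$
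Balls $B(x,r)$ are open. A measure is *$\sigma$-Frostman with constant $K$* if every ball of radius $r$ has mass at most $Kr^\sigma$. For a set $G$ of pairs, $G_z=\{x:(z,x)\in G\}$.

### Standing assumptions

By [6], a Borel set of dimension greater than $k-1$ in $\mathbb R^k$, $k\ge2$, contains every angle. So we may assume $n\ge3$, and $n\ge4$ in Theorem 2.

Fix a non-integer $s$ with
$$n/2<s<\min\{\dim_HE,\ n-1,\ n/2+1\},$$
taking $s>(n+1)/2$ for Theorem 2(a). Put $k=\lceil s\rceil$, so that $2\le k\le n-1$.

There is a compact $Y\subset E$ such that $\mu=\mathcal H^s|_Y$ is nonzero and $s$-Frostman with some constant $C_0$ [4, Cor. 4.12]. We may assume $Y=\operatorname{supp}\mu$. If $\mu$ gives positive mass to an affine $k$-plane, then $E$ contains every angle by the result just quoted. **We therefore assume that $\mu$ vanishes on all affine $k$-planes.**

Let $\mathcal M$ be the weakly compact set of probability measures on the closed unit ball that are $s$-Frostman with constant $2C_0$.

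Suppose $Y'\subset Y$ is Borel and $\mu(Y'\cap B(z,r))\ge r^s/2$. Normalize $\mu|_{Y'\cap B(z,r)}$ and push it forward by $x\mapsto(x-z)/r$. The result belongs to $\mathcal M$, and we call it a *blow-up of $Y'$ at $z$*. By the upper density theorem [11, Thm. 6.2], $\mu$-almost every $z\in Y'$ admits blow-ups with arbitrarily small $r$.

### Radial projections

For a measure $\lambda$ and $x\neq z$, define the Borel function
$$M_\sigma^\lambda(z,x)=\sup_{r>0}r^{-\sigma}\,(\pi_z\lambda)\big(B(\pi_z x,r)\big).$$
If $M^\lambda_\sigma\le K$ on $G$, then each $\pi_z(\lambda|_{G_z})$ is $\sigma$-Frostman with constant $2^\sigma K$.

**Ren's theorem** [15, Prop. 9.1]. *Let $1\le k\le n-1$, $s'\in(k-1,k]$ and $\eta>0$. Let $\lambda_1,\lambda_2$ be probability measures on $\mathbb R^n$ with disjoint compact supports and finite $s'$-energy, both vanishing on all affine $k$-planes. Then, for $\lambda_1$-almost every $z$, every Borel set $X$ with $\lambda_2(X)>0$ satisfies $\dim_H\pi_z(X)\ge s'-\eta$.*

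**Lemma 2.1.** Let $\lambda$ be a compactly supported $s$-Frostman measure that vanishes on all affine $k$-planes, and let $0<\sigma<s$. Then $M_\sigma^\lambda<\infty$ almost everywhere with respect to $\lambda\times\lambda$.

*Proof.* Cover the complement of the diagonal by countably many products of disjoint closed balls. Apply Ren's theorem to each, with $k-1<s'<s$ and $s'-\eta>\sigma$. It follows that, for almost every $z$, the measure $\pi_z\lambda$ vanishes on all Borel sets of dimension at most $\sigma$.

The points where a finite measure has infinite upper $\sigma$-density form an $\mathcal H^\sigma$-null set [11, Thm. 6.9]. The lemma follows. ∎

We also need a weaker bound that is uniform on $\mathcal M$. It is a variant of Orponen's theorem [13], combined with the projection trick of [3].

**Lemma 2.2.** If $0<\rho<k-1$, then $\sup_{\lambda\in\mathcal M}(\lambda\times\lambda)\{M_\rho^\lambda>K\}\to0$ as $K\to\infty$.

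*Proof.* Call a pair *$\delta$-heavy* if it lies on a line whose $\delta$-neighbourhood has mass greater than $\delta^\rho$. If a pair is not $\delta$-heavy for any dyadic $\delta\le\delta_0$, then $M^\lambda_\rho\lesssim\delta_0^{-\rho}$ at that pair. So it suffices to bound the measure of the $\delta$-heavy pairs by a fixed positive power of $\delta$.

Fix $s_1\in(k-1,s)$. By averaging over the Grassmannian, some orthogonal projection $\nu$ of $\lambda$ to a $k$-dimensional subspace has $I_{s_1}(\nu)\lesssim1$. Heavy pairs for $\lambda$ project to heavy pairs for $\nu$, so we work with $\nu$ in $\mathbb R^k$.

For $e\in S^{k-1}$, let $\Pi_e$ be the projection onto $e^\perp$. For $w\in e^\perp$ put
$$\varphi_\delta(w)=\delta^{1-k}\exp(-\pi|w|^2/\delta^2),\qquad F(e,w)=\int\varphi_\delta(w-\Pi_ex)\,d\nu(x).$$
Let $(z,x)$ lie on a heavy line with direction $e_0$. If $|e-e_0|<\delta$ and $|w-\Pi_ez|<\delta$, then $F(e,w)\ge L:=c\delta^{\rho+1-k}$, and both $\varphi_\delta(w-\Pi_ez)$ and $\varphi_\delta(w-\Pi_ex)$ are $\gtrsim\delta^{1-k}$. These $(e,w)$ form a set of measure $\gtrsim\delta^{2(k-1)}$. By Fubini's theorem,
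$$(\nu\times\nu)\{\delta\text{-heavy pairs}\}\lesssim\iint_{F\ge L}F^2\,dw\,de.$$

Take $N=c'L^{1/(k-1)}$ with $c'$ small. The frequencies $|\xi|\le N$ in the variable $w$ contribute at most $L/2$ to $|F|$. By Plancherel's theorem, the last integral is therefore
$$\lesssim\int_{S^{k-1}}\int_{\xi\in e^\perp,\,|\xi|>N}|\widehat\nu(\xi)|^2\,d\xi\,de=C\int_{|\xi|>N}\frac{|\widehat\nu(\xi)|^2}{|\xi|}\,d\xi\lesssim N^{k-1-s_1}.$$
This is a positive power of $\delta$, up to a constant. ∎

## 3. Right angles

The next lemma is a projection estimate in which the directions may depend on the point.

**Lemma 3.1.** Suppose $\sigma>0$ and $\epsilon:=(s+\sigma-n)/2>0$. Let $\lambda$ be an $s$-Frostman measure on the closed unit ball. Let $(\nu_z)$ be a Borel family of $\sigma$-Frostman measures on $\{p\in\mathbb R^{n-1}:|p|\le1\}$. Suppose all the Frostman constants are at most $K$. Let $\Lambda$ be the distribution of
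$$(p,1)\cdot(y-z)\quad\text{under}\quad d\nu_z(p)\,d\lambda(z)\,d\lambda(y).$$
Fix an even Schwartz function $\phi$ with $1_{[-1,1]}\le\widehat\phi\le1_{[-2,2]}$, and put $\phi_j=2^j\phi(2^j\cdot)$ for $j\ge0$. Then, with constants depending only on $n,s,\sigma,K,\phi$:

1. $\Lambda$ has a continuous density, with $\|\Lambda\|_\infty\lesssim|\lambda|$ and $\|\Lambda-\Lambda*\phi_j\|_\infty\lesssim2^{-j\epsilon}|\lambda|$.
2. The part of $\Lambda$ coming from $|y-z|<\eta$ has density $\lesssim\eta^{s-1}$.

*Proof.* Let $j\ge1$, $\delta=2^{-j}$ and $\psi_j=\phi_j-\phi_{j-1}$. Define
$$U(p,h)=\int\psi_j\big(h-(p,1)\cdot y\big)\,d\lambda(y).$$
Let $\Gamma$ be the distribution of $(p,(p,1)\cdot z)\in\mathbb R^n$ under $d\nu_z(p)\,d\lambda(z)$. Then
$$\Lambda*\psi_j(h_0)=\int U(p,h+h_0)\,d\Gamma(p,h).\tag{3.1}$$
Let $Q$ range over the cubes of any $\delta$-grid that meet $\{|p|\le1\}\times\mathbb R$. We estimate $U$ and $\Gamma$ on these cubes.

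*The function $U$.* If $|F|\le1$, then majorizing a ball by a Gaussian gives
$$\int_{|\xi|\le R}|\widehat{F\lambda}|^2\lesssim R^n\iint e^{-\pi R^2|x-y|^2}d\lambda(x)\,d\lambda(y)\lesssim R^{n-s}|\lambda|.$$
For a multi-index $\beta$, the Fourier transform of $\partial^\beta U$ in $h$ is
$$(2\pi i\tau)^{|\beta|}\,\widehat{\psi_j}(\tau)\,\widehat{F\lambda}(\tau p,\tau),$$
where $F$ is a monomial up to sign. It is supported where $|\tau|\approx\delta^{-1}$. The map $(p,\tau)\mapsto(\tau p,\tau)$ has Jacobian $|\tau|^{n-1}$. Hence
$$\sum_Q\int_Q|\partial^\beta U|^2\lesssim\delta^{-2|\beta|}\,\delta^{s-1}|\lambda|.$$
The Sobolev inequality $\sup_Q|U|^2\lesssim\sum_{|\beta|\le n}\delta^{2|\beta|-n}\int_Q|\partial^\beta U|^2$ now gives
$$\sum_Q\sup_Q|U|^2\lesssim\delta^{s-1-n}|\lambda|.\tag{3.2}$$

*The measure $\Gamma$.* Suppose $(p,(p,1)\cdot z)$ and $(p',(p',1)\cdot y)$ lie in the same cube. Then $|p-p'|\lesssim\delta$ and $|(p,1)\cdot(y-z)|\lesssim\delta$. Integrating first in $p'$ against $\nu_y$, we get
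$$\sum_Q\Gamma(Q)^2\lesssim\delta^\sigma\Lambda([-C\delta,C\delta])\lesssim\delta^{\sigma+1}\|\Lambda*\phi_j\|_\infty.\tag{3.3}$$
For the second inequality, choose a Schwartz function $\chi\ge1_{[-C,C]}$ with $\widehat\chi$ supported in $[-1,1]$. Then $\chi(\cdot/\delta)$ has the same integral against $\Lambda$ as against $\Lambda*\phi_j$.

*Closing the estimate.* By (3.1)–(3.3) and Cauchy–Schwarz,
$$\|\Lambda*\psi_j\|_\infty\lesssim2^{-j\epsilon}\big(|\lambda|\,\|\Lambda*\phi_j\|_\infty\big)^{1/2}.\tag{3.4}$$
Put $A_j=\max_{i\le j}\|\Lambda*\phi_i\|_\infty$, which is finite. Since $A_0\lesssim|\lambda|$, summing (3.4) gives $A_j\lesssim|\lambda|+(|\lambda|A_j)^{1/2}$. Thus $A_j\lesssim|\lambda|$. Substituting this in (3.4) and summing the tail proves (1).

For (2), take boundedly overlapping balls $B$ of radius $2\eta$ such that each pair with $|y-z|<\eta$ lies in one of them. Rescale $(2\eta)^{-s}\lambda|_B$ to the unit ball. The resulting measure is $s$-Frostman with constant $K$. By (1), the pairs in $B$ contribute density
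$$\lesssim\eta^{2s}\cdot\eta^{-1}\cdot\eta^{-s}\lambda(B).$$
Summing over $B$ proves (2). ∎

**Proof of Theorem 1.** Suppose that $Y$ contains no right angle. Choose $\sigma\in(n-s,s)$. By Lemma 2.1, there is a compact set $G\subset Y\times Y$ of positive measure, disjoint from the diagonal, on which $M^\mu_\sigma$ is bounded.

After shrinking $G$ and rotating, we may assume that for all $(z,x)\in G$ the vector $x-z$ is a positive multiple of $(p(z,x),1)$, with $|p(z,x)|\le1$. Let $\nu_z$ be the image of $\mu|_{G_z}$ under $p(z,\cdot)$. These measures are uniformly $\sigma$-Frostman.

By Lusin's theorem, $z\mapsto\nu_z$ is weakly continuous and nonzero on a compact set $Y'\subset Y$ of positive measure. Choose $z_0\in Y'$ and blow-ups $\lambda_i$ of $Y'$ at $z_0$ with radii $r_i\to0$. Let $\Lambda_i$ be the density given by Lemma 3.1 for $\lambda_i$ and the family $w\mapsto\nu_{z_0+r_iw}$.

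*First, $\Lambda_i(0)=0$.* Fix $\eta>0$. The triples with $(z,x)\in G$, $y\in Y$ and $|y-z|\ge\eta r_i$ form a compact set on which $(p(z,x),1)\cdot(y-z)\ne0$. They contribute nothing to $\Lambda_i$ near $0$. So Lemma 3.1(2) gives $\Lambda_i(0)\lesssim\eta^{s-1}$. Since $s>1$, we may let $\eta\to0$.

*Second, $\Lambda_i(0)>0$ for large $i$.* We have $|\widehat{\lambda_i}(\xi)|\ge1/2$ for $|\xi|\le1/6$. Hence, for all $j\ge0$ and $|p|\le1$,
$$\iint\phi_j\big((p,1)\cdot(y-w)\big)\,d\lambda_i(y)\,d\lambda_i(w)=\int\widehat\phi(2^{-j}\tau)\,|\widehat{\lambda_i}(\tau p,\tau)|^2\,d\tau\ge\frac1{20}.$$
As $i\to\infty$, the measures $\nu_{z_0+r_iw}$ converge weakly to $\nu_{z_0}$, uniformly for $w\in\operatorname{supp}\lambda_i$. For fixed $j$, the integrands on the left are equicontinuous in $p$. Therefore
$$\liminf_i\,(\Lambda_i*\phi_j)(0)\ge|\nu_{z_0}|/20.$$
Lemma 3.1(1) gives $\liminf_i\Lambda_i(0)\ge|\nu_{z_0}|/20-C2^{-j\epsilon}$, which is positive for large $j$. This is a contradiction. ∎

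## 4. A positivity inequality for directions

Fix $t$ with $\max\{n/2,k-1\}<t<s$, taking $t>(n+1)/2$ for Theorem 2(a). Put
$$\gamma=t-n/2\in(0,1).$$
For a compactly supported measure $\lambda$ of finite $t$-energy, define measures $f_\lambda$ and $g_\lambda$ on $S$ by
$$\int\psi\,df_\lambda=\iint\psi(\pi_zx)\,\frac{d\lambda(x)\,d\lambda(z)}{|x-z|^t},\qquad
\int\psi\,dg_\lambda=c_{n,t}\int\psi\Big(\frac\xi{|\xi|}\Big)|\widehat\lambda(\xi)|^2|\xi|^{t-n}\,d\xi,$$
where $c_{n,t}=\pi^{t-n/2}\Gamma(\frac{n-t}2)/\Gamma(\frac t2)$. Both measures are even. By the Fourier formula for energy, both have mass $I_t(\lambda)$.

For $\lambda\in\mathcal M$ we have $2^{-t}\le I_t(\lambda)\lesssim1$. Moreover, if $t<t'<s$, Hölder's inequality gives, for every Borel set $X$ of pairs,
$$\iint_X|x-z|^{-t}\,d\lambda\,d\lambda\lesssim(\lambda\times\lambda)(X)^{1-t/t'}.\tag{4.1}$$
In particular, pairs near the diagonal contribute uniformly little, so $\lambda\mapsto f_\lambda$ is weakly continuous on $\mathcal M$.

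**Proposition 4.1.** Let $\lambda,\lambda'$ be compactly supported measures of finite $t$-energy. For every continuous $\psi\ge0$ on $[-1,1]$,
$$\iint\psi(\theta\cdot v)\,df_\lambda(\theta)\,df_{\lambda'}(v)\ \ge\ 2^{-n}\Big(1-\frac{(n-t)^2}{t^2}\Big)I_t(\lambda)\,I_t(\lambda')\int_S\psi(v_1)\,dm(v).$$
The constant is positive because $t>n/2$.

*Proof.* Let $H$ be a spherical harmonic of degree $\ell$. By Bochner's formula [16, Ch. III, §3.3], the Fourier transform of $H(x/|x|)|x|^{-t}$ is
$$i^{-\ell}\pi^{t-n/2}\,\frac{\Gamma((\ell+n-t)/2)}{\Gamma((\ell+t)/2)}\,H(\xi/|\xi|)\,|\xi|^{t-n}.$$
Mollify this kernel by a Gaussian, integrate it at $x-z$ against $\lambda\times\lambda$, and remove the mollification by dominated convergence. For $\ell=2j$ we obtain
$$\int H\,df_\lambda=(-1)^j\beta_j\int H\,dg_\lambda,\qquad\beta_j=\prod_{i=0}^{j-1}\frac{(n-t)/2+i}{t/2+i}.\tag{4.2}$$
For odd $\ell$ both integrals vanish.

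Since $\gamma>0$, the number $\beta_j$ is the $j$-th moment of the Beta distribution with parameters $(n-t)/2$ and $\gamma$. Let $R\in(0,1)$ be the square root of the product of two independent random variables with this distribution. Then $\mathbb E R^{2j}=\beta_j^2$.

Let $Z_\ell(\theta\cdot v)$ be the reproducing kernel for harmonics of degree $\ell$. The Poisson kernel is
$$\mathcal P_r(\omega,v)=\frac{1-r^2}{|r\omega-v|^n}=\sum_\ell r^\ell Z_\ell(\omega\cdot v).$$
Define a contraction $T_r$ of $C[-1,1]$ by
$$(T_r\psi)(\omega\cdot\omega')=\int\mathcal P_r(\omega,v)\,\psi(v\cdot\omega')\,dm(v).$$
Then $T_rZ_\ell=r^\ell Z_\ell$. We claim that
$$\iint\psi(\theta\cdot v)\,df_\lambda\,df_{\lambda'}=\mathbb E\iint(T_R\psi)(\omega\cdot\omega')\,dg_\lambda(\omega)\,dg_{\lambda'}(\omega').$$
For $\psi=Z_\ell$, expand $Z_\ell$ in an orthonormal basis of harmonics and apply (4.2) in each variable; the two signs cancel. The $Z_\ell$ span the polynomials, so the claim holds for all continuous $\psi$.

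Finally, $\mathcal P_r\ge2^{-n}(1-r^2)$ and $\mathbb E(1-R^2)=1-\beta_1^2$, where $\beta_1=(n-t)/t$. ∎

## 5. Positivity survives the removal of small mass

Call a measure $a$ an *$\varepsilon$-part* of $f$ if $0\le a\le f$ and $|f|-|a|\le\varepsilon$. We need Proposition 4.1 for $\varepsilon$-parts, near a given angle. In this section $n\ge4$, so $t>2$.

**Lemma 5.1.** There is a real kernel $\kappa(u,B)$, defined for $0<u<1$, $0\le B\le1$ and $B\ne1-u$, with the following properties.

1. For $\lambda\in\mathcal M$ and $\theta\in S$, the distribution of $(\theta\cdot v)^2$ under $df_\lambda(v)$, restricted to $(0,1)$, has density
$$h^\lambda_\theta(u)=\int\kappa\big(u,(\theta\cdot\omega)^2\big)\,dg_\lambda(\omega).$$
2. $|\kappa(u,B)|\lesssim|1-u-B|^{\gamma-1}$.
3. If $n\equiv6\pmod8$, then $\kappa(u,B)\le C$.

The constants are uniform for $u$ in compact subsets of $(0,1)$.

*Proof.* Write $A=(\theta\cdot v)^2$ and $B=(\theta\cdot\omega)^2$. For $p,q>0$, dilate $\lambda$ by $\sqrt p$ on $\theta^\perp$ and by $\sqrt q$ along $\theta$. The Fourier formula for the $t$-energy of the dilated measure reads
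$$\int\big(p(1-A)+qA\big)^{-t/2}\,df_\lambda(v)=p^{-\frac{n-1}2}q^{-\frac12}\int\Big(\frac{1-B}p+\frac Bq\Big)^{-\frac{n-t}2}dg_\lambda(\omega).$$
With principal branches, both sides are holomorphic for $\operatorname{Re}p,\operatorname{Re}q>0$. So the identity holds there.

Take $p=1-i\tau u$ and $q=1+i\tau(1-u)$ with $\tau\in\mathbb R$, and put $d=1-u-B$. Then $(1-B)/p+B/q=(1+i\tau d)/(pq)$. Following the branches continuously from $\tau=0$, we get
$$\int\big(1+i\tau(A-u)\big)^{-t/2}\,df_\lambda=\int W_u(\tau)\,(1+i\tau d)^{-\frac{n-t}2}\,dg_\lambda,\tag{5.1}$$
where
$$W_u(\tau)=(1-i\tau u)^{-\frac{t-1}2}\big(1+i\tau(1-u)\big)^{\frac{n-t-1}2}.$$

Define
$$\kappa(u,B)=\frac{t-2}{4\pi}\int_{\mathbb R}W_u(\tau)\,(1+i\tau d)^{-\frac{n-t}2}\,d\tau.$$
We have $|W_u(\tau)|\lesssim|\tau|^{-\gamma}$, with $\gamma<1$ and $\gamma+\frac{n-t}2=\frac t2>1$. So the integral converges absolutely, and rescaling $\tau$ by $|d|$ proves (2). The integral is real, because replacing $\tau$ by $-\tau$ conjugates the integrand.

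For (1), let
$$\chi(x)=\int_{-1}^1(1+i\tau x)^{-t/2}\,d\tau=\frac{4\operatorname{Im}(1-ix)^{1-t/2}}{(t-2)\,x}.$$
This function is integrable, since $t>2$. Cauchy's theorem in the upper half-plane gives $\mathrm{p.v.}\int(1-ix)^{1-t/2}\,dx/x=i\pi$. Hence $\int\chi=4\pi/(t-2)$.

Integrate (5.1) over $|\tau|\le T$ and multiply by $(t-2)/(4\pi)$. The left side becomes
$$\frac{t-2}{4\pi}\int T\chi\big(T(A-u)\big)\,df_\lambda.$$
As $T\to\infty$, this function of $u$ converges weakly to the distribution of $A$. The right side converges to $h_\theta^\lambda$ in $L^1_{\rm loc}(0,1)$, by dominated convergence and the estimate used for (2). This proves (1).

For (3), note that as $\tau\to\pm\infty$,
$$W_u(\tau)=C(u)\,e^{\pm i\pi(n-2)/4}\,|\tau|^{-\gamma}+O(|\tau|^{-\gamma-1}),\qquad C(u)>0.$$
If $n\equiv6\pmod8$, both phases equal $-1$. Then $W_u(\tau)+C(u)|\tau|^{-\gamma}$ is integrable in $\tau$, locally uniformly in $u$. Consequently
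$$\kappa(u,B)=-\frac{t-2}{2\pi}\,C(u)\,|d|^{\gamma-1}\operatorname{Re}\int_0^\infty\tau^{-\gamma}(1+i\tau)^{-\frac{n-t}2}\,d\tau+O(1).$$
Rotating the contour to $\tau=-iy$ shows that the real part equals
$$\sin(\pi\gamma/2)\int_0^\infty y^{-\gamma}(1+y)^{-\frac{n-t}2}\,dy>0.$$
This proves (3). ∎

A similar favourable sign is exploited for cones over finite fields in [9].

**Proposition 5.2.** Suppose that $\gamma>1/2$ or $n\equiv6\pmod8$. Let $0<|c|<1$. There are $\varepsilon,c_1>0$ such that, for all $\lambda,\lambda'\in\mathcal M$ and all $\varepsilon$-parts $a$ of $f_\lambda$ and $b$ of $f_{\lambda'}$,
$$(a\times b)\{(\theta,v):\theta\cdot v\in J\}\ge c_1|J|$$
for every sufficiently short interval $J$ containing $c$.

*Proof.* Proposition 4.1 gives such a bound for $f_\lambda\times f_{\lambda'}$. Also
$$a\times b\ge f_\lambda\times f_{\lambda'}-(f_\lambda-a)\times f_{\lambda'}-f_\lambda\times(f_{\lambda'}-b).$$
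By symmetry, it suffices to show that for some fixed $\beta>0$,
$$\big((f_\lambda-a)\times f_{\lambda'}\big)\{\theta\cdot v\in J\}\lesssim\varepsilon^\beta|J|.\tag{5.2}$$
Put $J^2=\{x^2:x\in J\}$. The left side of (5.2) is at most
$$\int\!\!\int_{J^2}h_\theta^{\lambda'}(u)\,du\,d(f_\lambda-a)(\theta).$$
If $n\equiv6\pmod 8$, Lemma 5.1(3) gives (5.2) with $\beta=1$.

Now suppose $\gamma>1/2$. Apply Lemma 5.1(1),(2) to $\lambda$ with axis $\omega$, and integrate the density over an interval. For $u$ near $c^2$, all $\omega\in S$ and all small $\delta$, this gives
$$f_\lambda\{\theta:|1-u-(\theta\cdot\omega)^2|\le\delta\}\lesssim\delta^\gamma.$$
Choose $q>1$ with $q(1-\gamma)<\gamma$. Then $\theta\mapsto|1-u-(\theta\cdot\omega)^2|^{\gamma-1}$ is bounded in $L^q(f_\lambda)$, uniformly in $u,\omega,\lambda$. By Lemma 5.1(2) and Minkowski's inequality, so is $\theta\mapsto h_\theta^{\lambda'}(u)$. Hölder's inequality gives (5.2) with $\beta=1-1/q$. ∎

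## 6. From two directions to a common vertex

So far we have studied the angle between two independently chosen segments. We now make the segments share an endpoint.

Let $\mathcal F(\sigma,K)$ be the weakly compact set of $\sigma$-Frostman measures on $S$ with constant $K$. The following is a spherical form of the Mattila–Sjölin theorem [12].

**Lemma 6.1.** Let $0<\sigma,\rho\le n-1$ with $\sigma+\rho>n$. If $a\in\mathcal F(\sigma,K)$ and $b\in\mathcal F(\rho,K)$, then the distribution of $\theta\cdot v$ under $a\times b$ has a density $D_c(a,b)$ for $c\in(-1,1)$. This density is jointly continuous on $(-1,1)\times\mathcal F(\sigma,K)\times\mathcal F(\rho,K)$.

*Proof.* Let $a_\ell,b_\ell$ be the spherical harmonic components of $a,b$. For $L\ge2$ and $r=1-1/L$, we have $\mathcal P_r(\theta,v)\lesssim L^{-1}(L^{-1}+|\theta-v|)^{-n}$. Thus
$$\sum_{\ell\le L}\|a_\ell\|_2^2\lesssim\iint\mathcal P_r\,da\,da\lesssim_K L^{n-1-\sigma},$$
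and similarly for $b$.

Let $w(c)$ be the density of $v_1$ under $m$. Testing against smooth functions shows that the distribution of $\theta\cdot v$ has the expansion
$$w(c)\sum_\ell\frac{Z_\ell(c)}{Z_\ell(1)}\,\langle a_\ell,b_\ell\rangle.$$
Locally uniformly in $(-1,1)$ we have $|Z_\ell(c)/Z_\ell(1)|\lesssim(1+\ell)^{-(n-2)/2}$ [17, §7.33]. By Cauchy–Schwarz, the terms with $L\le\ell<2L$ contribute $O(L^{(n-\sigma-\rho)/2})$. So the series converges uniformly in $a,b$ and locally uniformly in $c$. Each term is jointly continuous. ∎

The function $D_c$ is nonnegative, symmetric and bilinear. It has three further properties.

* **(D1)** If $D_c(a,b)>0$, then $\theta\cdot v=c$ for some $\theta\in\operatorname{supp}a$ and $v\in\operatorname{supp}b$.
* **(D2)** In each argument, $D_c$ commutes with averages of Borel families that have a common Frostman constant.
* **(D3)** Suppose $D_c(a^i,b^l)=0$ for all $i,l\in\mathbb N$. If $a\ll\sum_ia^i$ and $b\ll\sum_lb^l$ are Frostman with exponents summing to more than $n$, then $D_c(a,b)=0$.

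Property (D1) follows from compactness of the supports, and (D2) from the uniformly convergent series. For (D3), put $a_N=\min(a,N\sum_{i\le N}a^i)$ and define $b_N$ likewise. Comparing continuous densities gives $D_c(a_N,b_N)=0$. Since $a_N\uparrow a$ and $b_N\uparrow b$, Lemma 6.1 gives $D_c(a,b)=0$.

We use two ways of discarding pairs.

**(P1)** Let $0<\sigma<s$. By Lemma 2.1, there are increasing compact sets $G^i\subset Y\times Y$ that avoid the diagonal, have union of full measure, and on each of which $M^\mu_\sigma$ is bounded. Put
$$a^i_z=\pi_z(\mu|_{G^i_z}).$$
For each $i$ these measures are uniformly $\sigma$-Frostman, and $\operatorname{supp}a_z^i\subset\pi_z(Y\setminus\{z\})$. For almost every $z$ we have $a_z^i\uparrow\pi_z\mu$.

**(P2)** Let $0<\rho<k-1$ and $\varepsilon>0$. There is $K_\varepsilon$ such that, for every $\lambda\in\mathcal M$, the measure $f_\lambda$ has an $\varepsilon$-part $\int b_w\,d\lambda(w)$, where $(b_w)$ is a Borel family satisfying
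$$b_w\in\mathcal F(\rho,K_\varepsilon),\qquad b_w\ll\pi_w\lambda,\qquad\operatorname{supp}b_w\subset\pi_w(\operatorname{supp}\lambda\setminus\{w\}).$$
To see this, use Lemma 2.2 to choose a compact $G\subset(\operatorname{supp}\lambda)^2$ of nearly full measure on which $M_\rho^\lambda(w,x)$ and $|x-w|^{-1}$ are bounded independently of $\lambda$. Let $b_w$ be the image under $\pi_w$ of $1_G(w,x)|x-w|^{-t}\,d\lambda(x)$. The lost mass is controlled by (4.1).

If $\lambda$ vanishes on all affine $k$-planes, the same construction with Lemma 2.1 gives a $\sigma$-Frostman $\varepsilon$-part for any $\sigma<s$. Its constant may depend on $\lambda$.

**Proposition 6.2.** Suppose $s+k-1>n$, and choose positive $\sigma<s$ and $\rho<k-1$ with $\sigma+\rho>n$. Let $Z\subset(-1,1)$ be a nonempty compact set disjoint from $\cos\mathcal A(Y)$.

Then, for all $\varepsilon,\eta>0$, there are $\lambda,\lambda'\in\mathcal M$, a $\rho$-Frostman $\varepsilon$-part $a$ of $f_\lambda$, and a $\sigma$-Frostman $\varepsilon$-part $b$ of $f_{\lambda'}$, such that
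$$D_c(a,b)\le\eta\quad\text{for all }c\in Z.$$

*Proof.* **Step 1: passing to tangent measures.** By Lusin's theorem, there is a compact $Y_1\subset Y$ of positive measure on which all the maps $z\mapsto a_z^i$ are continuous and $a_z^i\uparrow\pi_z\mu$.

For every $z$ in a full-measure subset $Y_2\subset Y_1$, choose blow-ups $\lambda_j$ of $Y_1$ at $z$, with radii $r_j\to0$, that converge to some $\lambda^z\in\mathcal M$. These choices need not be measurable in $z$. We claim that for $z\in Y_2$ and $c\in Z$,
$$D_c(a,b)=0\tag{6.1}$$
whenever $a\ll\pi_z\mu$ and $b\ll f_{\lambda^z}$ are Frostman with exponents summing to more than $n$.

Fix $l\in\mathbb N$. Let $b_j=\int b_{j,w}\,d\lambda_j(w)$ be the $(1/l)$-part of $f_{\lambda_j}$ given by (P2). For $w\in\operatorname{supp}\lambda_j$, the point $z'=z+r_jw$ lies in $Y_1$. Both $a^i_{z'}$ and $b_{j,w}$ have support in $\pi_{z'}(Y\setminus\{z'\})$. By (D1),
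$$D_c(a^i_{z'},b_{j,w})=0.$$
Since $z'\mapsto a^i_{z'}$ is continuous on $Y_1$, the uniform continuity in Lemma 6.1 gives $D_c(a_z^i,b_{j,w})\to0$, uniformly in $w$. By (D2), $D_c(a^i_z,b_j)\to0$.

Let $b^l$ be a subsequential limit of $(b_j)$. It is a $(1/l)$-part of $f_{\lambda^z}$, and $D_c(a^i_z,b^l)=0$ for all $i$. Since $f_{\lambda^z}\ll\sum_lb^l$, property (D3) proves (6.1).

**Step 2: for almost every $z\in Y_2$, the measure $\lambda^z$ vanishes on all affine $k$-planes.** Suppose $\lambda^z$ has nonzero restriction $\lambda_0$ to a $k$-plane parallel to the subspace $V=V_z$. Let $m_V$ be normalized surface measure on $S\cap V$, and let $P_V$ be the projection onto $V$.

We first show that $m_V\ll f_{\lambda^z}$. For $e\in S\cap V$, let $\Pi_e$ be the projection onto $V\cap e^\perp$. By Cauchy–Schwarz,
$$\delta^{1-k}(\lambda_0\times\lambda_0)\{|\Pi_e(x-y)|\le\delta\}\gtrsim|\lambda_0|^2.$$
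Integrate this against $\psi(e)\,dm_V(e)$, where $\psi\ge0$ is even and continuous. For $u\in V\setminus\{0\}$, the quantity
$$\delta^{1-k}\int_{|\Pi_eu|\le\delta}\psi\,dm_V$$
is $O(|u|^{1-k})$ and tends to $C\psi(u/|u|)|u|^{1-k}$ as $\delta\to0$. Since $t>k-1$, dominated convergence gives $|\lambda_0|^2\int\psi\,dm_V\lesssim\int\psi\,df_{\lambda^z}$. Both measures are even, so $m_V\ll f_{\lambda^z}$.

Fix $c\in Z$. As $m_V$ is $\rho$-Frostman, (6.1) gives $D_c(a_z^i,m_V)=0$ for all $i$. On the other hand, if $|P_V\theta|\ge|c|+\delta$, the density of $\theta\cdot v$ under $dm_V(v)$ is bounded below near $c$, uniformly in $\theta$. Hence every $a_z^i$, and therefore $\pi_z\mu$, vanishes on the open set $\{|P_V\theta|>|c|\}$. Since $Y=\operatorname{supp}\mu$,
$$|P_{V_z}(x-z)|\le|c|\,|x-z|\quad\text{for all }x\in Y.\tag{6.2}$$

Divide all such points $z$ into finitely many classes, in each of which $\|P_{V_z}-P_{V_0}\|\le(1-|c|)/2$ for a fixed subspace $V_0$. By (6.2), projection onto $V_0^\perp$ is bi-Lipschitz on that class. So each class has dimension at most $n-k<s$ and is $\mu$-null.

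**Step 3: removing the dependence on $z$.** By Step 2, for almost every $z\in Y_2$ we can choose a $\sigma$-Frostman $\varepsilon$-part $b^z$ of $f_{\lambda^z}$. The functions $(c,a)\mapsto D_c(a,b^z)$ belong to the separable space $C(Z\times\mathcal F(\rho,K_\varepsilon))$. So there is a set $Y_3\subset Y_2$ of positive outer measure on which these functions are all within $\eta$ of each other.

Fix $z_*\in Y_3$ and put $\lambda'=\lambda^{z_*}$ and $b=b^{z_*}$. By (6.1),
$$D_c(a,b)\le\eta\quad\text{whenever }z\in Y_3,\ c\in Z,\ a\in\mathcal F(\rho,K_\varepsilon),\ a\ll\pi_z\mu.\tag{6.3}$$

Let $Y_4\subset Y$ be a Borel hull of $Y_3$, so that every Borel subset of $Y_4\setminus Y_3$ is null. Let $\lambda$ be any blow-up of $Y_4$, say at $z_0$ with radius $r$. Let $a=\int a_w\,d\lambda(w)$ be the $\varepsilon$-part of $f_\lambda$ given by (P2).

We have $a_w\ll\pi_{z_0+rw}\mu$. By (6.3), the Borel set
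$$\{w:\max_{c\in Z}D_c(a_w,b)>\eta\}$$
contains no $w$ with $z_0+rw\in Y_3$. It is therefore $\lambda$-null. Property (D2) now gives $D_c(a,b)\le\eta$ on $Z$. ∎

## 7. Proofs of Theorems 2 and 3

If $n$ is even, then $k-1\ge n/2$. If $n$ is odd and $s>(n+1)/2$, then $k-1\ge(n+1)/2$. In both cases $s+k-1>n$, so Proposition 6.2 applies.

**Proof of Theorem 2.** The right angle is covered by Theorem 1. Suppose $Y$ omits another angle $\alpha\in(0,\pi)$, and put $c=\cos\alpha$. In case (a) we have $\gamma>1/2$, so Proposition 5.2 applies in both cases. Let $\varepsilon,c_1$ be its constants.

Apply Proposition 6.2 with $Z=\{c\}$ and $\eta=c_1/2$. It gives $\varepsilon$-parts $a,b$ with $D_c(a,b)\le c_1/2$. But Proposition 5.2 and the continuity of the density give $D_c(a,b)\ge c_1$. This is a contradiction. ∎

**Proof of Theorem 3.** *Almost every angle, for even $n$.* The set $\cos\mathcal A(Y)$ is a countable union of compact sets. If it does not have full measure in $(-1,1)$, choose a compact $Z\subset(-1,1)$ of positive measure disjoint from it. By Proposition 4.1, there is $c_2>0$ such that
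$$(f_\lambda\times f_{\lambda'})\{\theta\cdot v\in Z\}\ge c_2\quad\text{for all }\lambda,\lambda'\in\mathcal M.$$
For the measures $a,b$ of Proposition 6.2, this gives
$$c_2-C\varepsilon\le\int_ZD_c(a,b)\,dc\le2\eta.$$
That is false when $\varepsilon$ and $\eta$ are small.

*Density, for every $n$.* Suppose a nonempty open interval $J\subset(-1,1)$ is disjoint from $\cos\mathcal A(Y)$. Take a nonzero continuous $\psi\ge0$ supported in $J$. For almost every $z\in Y$, choose a limit $\lambda^z$ of blow-ups of $Y$ at $z$ with radii tending to $0$. Put
$$\Psi_z(\theta)=\int\psi(\theta\cdot v)\,df_{\lambda^z}(v).$$
Every $v\in\operatorname{supp}f_{\lambda^z}$ is a limit of directions $\pi_{z_j}y_j$ with $y_j,z_j\in Y$ tending to $z$. Hence $\pi_zx\cdot v\notin J$, and so $\Psi_z(\pi_zx)=0$, for all $x\in Y\setminus\{z\}$.

Let $\eta>0$. Since $C(S)$ is separable, there are a point $z_*$ and a set $Y'$ of positive outer measure with $\|\Psi_z-\Psi_{z_*}\|_\infty\le\eta$ for $z\in Y'$. By continuity, $\Psi_{z_*}(\pi_zx)\le\eta$ for all distinct $x,z\in\overline{Y'}$. For $\lambda=\mu|_{\overline{Y'}}$ we obtain
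$$\iint\psi(\theta\cdot v)\,df_\lambda(\theta)\,df_{\lambda^{z_*}}(v)\le\eta\,I_t(\lambda).$$
Since $I_t(\lambda^{z_*})\ge2^{-t}$, this contradicts Proposition 4.1 for small $\eta$.

*Interior.* We have shown that every nonempty open interval $J\subset(-1,1)$ meets $\cos\mathcal A(Y)$. Since $Y=\operatorname{supp}\mu$, the triples $(z,x,y)$ with $\pi_zx\cdot\pi_zy\in J$ have positive $\mu^3$-measure.

Use (P1) with $\sigma\in(n/2,s)$. For some $i$ and $z$, the measure $a^i_z\times a^i_z$ gives positive mass to $\{\theta\cdot v\in J\}$. By Lemma 6.1, $D_c(a_z^i,a_z^i)>0$ on an open subinterval of $J$. By (D1), this subinterval lies in $\cos\mathcal A(Y)$. ∎

**Remark.** If $k-1>n/2$, one can take $\sigma=\rho$ in Section 6 and use Lemma 2.2 in place of Lemma 2.1. The right angle is then covered by [6]. So Theorem 2(a) for odd $n$ does not depend on Ren's theorem. Embedding $\mathbb R^n$ in $\mathbb R^{n+1}$ for even $n$ shows that affirmative answers to Máthé's first two questions are also independent of it.
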